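\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,linkcolor=blue!55!black,citecolor=blue!55!black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\title{An FPTAS for Total Flow Time on a Fixed Number of Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider preemptive scheduling of $n$ jobs with release times on $m$
parallel machines, where jobs may move between machines. The goal is to
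minimize the total flow time. We give a deterministic
$(1+\varepsilon)$-approximation that takes $(n/\varepsilon)^{O(m)}N^{O(1)}$
time on inputs of length $N$, also when the machines have different speeds.
For every fixed $m$ this is a fully polynomial-time approximation scheme.
The best earlier polynomial-time guarantee was logarithmic, even for two
identical machines. For identical machines and integer data with total size
$P$, we find an optimal schedule in $P^{O(m)}N^{O(1)}$ time, so the problem
is only weakly NP-hard for fixed $m$. The algorithm is a dynamic program over
a recursive split of the time line. At each split, the relevant waiting jobs
form at most $m$ blocks from a list that depends on the input alone. Under
the Exponential Time Hypothesis, neither exponent can be lowered to $o(m)$.
\end{abstract}

\section{Introduction}\label{sec:introduction}
The flow time of a job is the time from its release to its completion. On one
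machine with preemption, the total flow time is minimized by always running
the job with the shortest remaining processing time
(SRPT)~\cite{Schrage}. On two machines this rule fails, because it can pay to
start a long job early so that no machine idles later.
Figure~\ref{fig:model} shows such an instance. We study the problem on $m$
machines with preemption and migration. For fixed $m$ it is denoted
$Pm\,|\,r_j,\mathrm{pmtn}\,|\sum F_j$ if the machines are identical and
$Qm\,|\,r_j,\mathrm{pmtn}\,|\sum F_j$ if they have speeds.

Du, Leung, and Young~\cite{DLY} proved in 1990 that the problem is NP-hard in
the ordinary sense on two identical machines. Leonardi and Raz~\cite{LR}
showed that SRPT is an $O(\log\min\{n/m,\rho\})$-approximation, where $\rho$
is the ratio of the largest to the smallest job size. Schuurman and
Woeginger~\cite{SW} ask for a constant factor in their list of ten open
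problems in scheduling. For fixed $m$, Armbruster, Rohwedder, and
Wiese~\cite{ARW24} gave an approximation scheme that runs in quasi-polynomial
time. To our knowledge, no constant factor was known in polynomial time for
any $m\ge2$, and it was open whether the problem is strongly NP-hard for
fixed $m$. We settle both questions for every fixed $m$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $n\ge2$ jobs, $m$ machines
with arbitrary speeds, and a rational $0<\varepsilon\le1$, computes a
preemptive schedule of total flow time at most $(1+\varepsilon)\OPT$ in
$(n/\varepsilon)^{O(m)}\poly(N)$ time, where $N$ is the length of the input.
\end{theorem}

For fixed $m$, this is a fully polynomial-time approximation scheme (FPTAS).
On identical machines with integer data, the same dynamic program finds an
optimal schedule in pseudo-polynomial time (Theorem~\ref{thm:exact}). In both
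results the exponent must grow linearly with $m$ unless the Exponential Time
Hypothesis fails (Proposition~\ref{prop:lower}).

\paragraph*{Approach.}
Our algorithm resembles in outline the method that Hwang~\cite{Hwang} developed for load balancing with
fixed time intervals. That method splits the time line recursively and gathers the
jobs present at each split into a few blocks. The blocks are cut out by two
orders of the jobs and do not depend on the solution. A dynamic program then
needs little information about each part of the time line.

Two things differ for flow time. First, the jobs present at a split depend on
the schedule, and many of them may be partly processed. Second, the
description of these jobs must be exact, since a tiny amount of leftover work
can keep one extra job waiting for a very long time. Where Hwang uses
rounded blocks and median cuts, we therefore use exact blocks at specially chosen
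times. Our two orders are by release time and by size.

Sections~\ref{sec:exchange}--\ref{sec:time} work with discrete time and equal
speeds. In a suitable optimal schedule, a job that runs while a shorter job
waits must later run whenever that job does (Section~\ref{sec:exchange}). So
at most $m-1$ longer jobs overtake any waiting job. From this we obtain, for
every size threshold, times at which the waiting jobs below the threshold are
all unstarted and form at most $m$ blocks (Section~\ref{sec:blocks}). Between
two consecutive such times, at most $2m$ jobs run above the threshold.
Lowering the threshold step by step gives a recursive split in which the work
of every part is described by $O(m)$ blocks and $O(m)$ single jobs
(Section~\ref{sec:dp}). Section~\ref{sec:speeds} rounds the input, simulates
speeds by a varying number of equal machines, and proves
Theorem~\ref{thm:main}.

\paragraph*{Related work.}
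Bansal~\cite{Bansal} gave a quasi-polynomial scheme for fixed $m$ when
migration is forbidden. The scheme of~\cite{ARW24} covers both variants, as
well as weights and unrelated machines, for quasi-polynomially bounded data.
Garg and Kumar~\cite{GK} obtained an $O(\log\rho)$-approximation for machines
with speeds. On one machine, weighted flow time has a polynomial-time
approximation scheme~\cite{ARW23}. When $m$ is part of the input, our problem
is strongly NP-hard~\cite{BBCDKS,BCDP}, but it is polynomial for jobs of
equal size on identical machines~\cite{BBCDKS}.

Our exchange property is a relative of the irreducible schedules
of~\cite{BBCDKS}, with remaining sizes in place of a fixed job order. Dynamic
programs indexed by a range in one job order and a threshold in another go
back to Lawler~\cite{Lawler} and Baptiste~\cite{Baptiste}. Job sets with
bounded descriptions also drive the recent algorithm for unit jobs with
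precedence constraints on three machines~\cite{OpenAI}. Rounding to
polynomially bounded data is standard for flow time~\cite{CK,Bansal}, and our
simulation of speeds follows the flow network of Federgruen and
Groenevelt~\cite{FG}.

\section{The model}\label{sec:model}
Job $j\in\{1,\ldots,n\}$ has a release time $r_j\ge0$ and a size $p_j>0$.
The machines have speeds $1=\sigma_1\ge\cdots\ge\sigma_m>0$, and they are
\emph{identical} if all speeds are~$1$. A schedule consists of finitely many
time intervals. In each of them every machine runs at most one released job,
and every job runs on at most one machine. Job $j$ completes at the time
$C_j$ when it has received $p_j$ work. The total flow time is
$\sum_j(C_j-r_j)$, and $\OPT$ is its infimum over all schedules. No speed
exceeds~$1$, so
\begin{equation}\label{eq:LB}
 \OPT\ge P:=\sum_jp_j.
\end{equation}
The data are binary rationals of total length $N$. The degree of $\poly(N)$
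never depends on $m$. A single job is trivial to schedule, so let $n\ge2$.

Any schedule can be made to end by $\max_jr_j+P$ without delaying a
completion. Consider its intervals after the last release. If one of them is
longer than the work done in it, do this work on machine~1, one job after
another, and move the rest of the schedule earlier. Afterwards these
intervals have total length at most $P$.

Hence, if two consecutive release times differ by more than $P$, the jobs
before and after the gap can be scheduled separately. We split at such gaps
as long as possible and shift each resulting instance to start at time~$0$.
We may thus assume that $\max_jr_j\le(n-1)P$, and it suffices to compare our
solution with schedules that end by time $nP$.

\begin{figure}[tb]
\centering
\begin{tikzpicture}[x=.85cm,y=.6cm,font=\scriptsize]
\def\cell#1#2#3#4{\draw[fill=black!#4] (#1,#2) rectangle ++(1,1);
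 \node at ({#1+.5},{#2+.5}) {$#3$};}
\node[anchor=west,font=\small\bfseries] at (-.2,2.7) {SRPT};
\cell{0}{1}{A}{0}\cell{0}{0}{B}{0}\cell{1}{1}{C}{20}\cell{2}{1}{C}{20}
\cell{2}{0}{D}{0}\cell{3}{1}{E}{0}\cell{3}{0}{F}{0}\cell{4}{1}{G}{0}
\cell{4}{0}{H}{0}\cell{5}{1}{I}{0}
\draw[->] (0,0)--(6.5,0);
\foreach \x in {0,...,6}{\node[below] at (\x,0) {$\x$};}
\begin{scope}[shift={(8.5,0)}]
\node[anchor=west,font=\small\bfseries] at (-.2,2.7) {An optimal schedule};
\cell{0}{1}{C}{20}\cell{1}{1}{C}{20}\cell{0}{0}{A}{0}\cell{1}{0}{B}{0}
\cell{2}{1}{D}{0}\cell{2}{0}{E}{0}\cell{3}{1}{F}{0}\cell{3}{0}{G}{0}
\cell{4}{1}{H}{0}\cell{4}{0}{I}{0}
\draw[->] (0,0)--(6.5,0);
\foreach \x in {0,...,6}{\node[below] at (\x,0) {$\x$};}
\end{scope}
\end{tikzpicture}
\caption{Two identical machines. Jobs $A,B,C$ have sizes $1,1,2$ and are
released at time~$0$. Two unit jobs are released at each of the times
$2,3,4$. The total flow time is $14$ on the left and $11$ on the right. On
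the right, $C$ runs while the shorter job $B$ waits, and then runs together
with $B$.}\label{fig:model}
\end{figure}

\paragraph*{Slotted instances.}
A \emph{slotted instance} has integer release times and sizes, a horizon $T$,
and a capacity $c_t\in\{0,\ldots,m\}$ for each \emph{slot}
$t=0,\ldots,T-1$. Slot $t$ stands for the time interval $[t,t+1)$. A
\emph{slotted schedule} chooses job sets $X_t$ with $|X_t|\le c_t$ such that
job $j$ lies in exactly $p_j$ of them, all with $t\ge r_j$. A job completes
at the end of its last slot. We only consider instances that have a slotted
schedule; in particular $p_j\le T$. The next lemma is a form of the known
integer preemption property~\cite{BCKQSS}.

\begin{lemma}[Integral slots]\label{lem:integral}
Let $d_j<T$ be integers, and let $x_{jt}\in[0,1]$ vanish unless
$r_j\le t\le d_j$. Suppose that $\sum_tx_{jt}=p_j$ for all $j$ and
$\sum_jx_{jt}\le c_t$ for all $t$. Then some slotted schedule has
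$\sum_jC_j\le\sum_j(d_j+x_{jd_j})$.
\end{lemma}
\begin{proof}
The conditions describe a bipartite flow polytope with integer data. So
$\sum_jx_{jd_j}$ is minimized over this polytope at an integral point $x'$.
This point is a slotted schedule in which $C_j\le d_j+x'_{jd_j}$.
\end{proof}

\section{An exchange property}\label{sec:exchange}
Consider a slotted schedule, and put $X_T=\emptyset$. Let $q_j(t)$ be the
number of slots $t'\ge t$ with $j\in X_{t'}$, that is, the remaining size of
$j$ at the start of slot $t$. Job $j$ is \emph{alive} in slot $t$ if
$r_j\le t$ and $q_j(t)>0$. It \emph{runs} if $j\in X_t$, and it \emph{waits}
if it is alive and does not run. It is \emph{fresh} at $t$ if $q_j(t)=p_j$.
The \emph{key} of an unfinished job and its \emph{initial key} are
\[
 \kappa_j(t)=n\bigl(q_j(t)-1\bigr)+j,\qquad \bar\kappa_j=n(p_j-1)+j.
\]
Keys order the jobs by remaining size, with ties broken by index. They lie in
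$\{1,\ldots,nT\}$, and the value of a key determines its job. A key never
increases, and it changes only after a slot in which the job runs.

Among the optimal slotted schedules, fix one for which the sequence
$\bigl(\sum_{j\in X_t}\kappa_j(t)\bigr)_{t=0}^{T-1}$ is lexicographically
smallest. We call it the \emph{canonical schedule}. The notation above refers
to it until the end of Section~\ref{sec:dp}. Only the analysis uses this
schedule.

\begin{lemma}[Overtaking]\label{lem:overtaking}
Suppose that in slot $s$ job $a$ waits, job $b$ runs, and
$\kappa_b(s)>\kappa_a(s)$. Then $b$ runs in every later slot in which $a$
runs.
\end{lemma}
\begin{proof}
Otherwise, let $t>s$ be the first slot in which $a$ runs and $b$ does not. We
construct an optimal schedule that agrees with the canonical one before slot
$s$ and runs $a$ in place of $b$ in slot $s$. This contradicts the
lexicographic choice. Both jobs are released by time $s$, so the exchanges
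below respect release times.

If $b$ runs in some slot after $t$, give slot $s$ to $a$ and slot $t$ to $b$.
Then $C_b$ stays the same and $C_a$ does not increase.

Now suppose that all slots of $b$ precede $t$. Among the slots from $s$ on,
let $S_a$ be those that contain $a$ but not $b$, and $S_b$ those that contain
$b$ but not $a$. The set $S_a$ contains the last slot of $a$, the first slot
of $S_b$ is $s$, and $|S_b|-|S_a|=q_b(s)-q_a(s)\ge0$. Give the first $|S_a|$
slots of $S_b$ to $a$, and give $S_a$ to $b$. From $s$ on, $a$ now runs only
in slots in which $b$ ran before, so it completes by the old $C_b$. Job $b$
completes at the old $C_a$. The total flow time does not increase.
\end{proof}

\section{Blocks of waiting jobs}\label{sec:blocks}
A \emph{block} is a set of the form
$\{j:r_j\in I,\ \bar\kappa_j\in I'\}$ for two intervals $I$ and $I'$. It is
the intersection of a range of the release order with a range of the size
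order. A nonempty block is determined by its extreme release times and its
extreme initial keys. So there are at most $n^4+1$ blocks, and they can be
listed from the input.

A \emph{level} is an integer $\theta\in\{1,\ldots,nT+1\}$. For
$0\le t\le T$, the \emph{queue} $Q_\theta(t)$ is the set of jobs that wait in
slot $t$ with a key less than $\theta$. Slot $t$ is a
\emph{$\theta$-separator} if all jobs of $Q_\theta(t)$ are fresh at $t$ and
\begin{equation}\label{eq:separator}
 Q_\theta(t)=U\setminus X_t\qquad
 \text{for a union $U$ of at most $m$ blocks.}
\end{equation}
We record three facts.
\begin{itemize}
\item[(S1)] Slots $0$ and $T$ are separators at every level. At $0$ all jobs
are fresh and one block suffices, and in slot $T$ no job is alive.
\item[(S2)] Every slot is a $1$-separator, since $Q_1(t)$ is empty.
\item[(S3)] A $\theta$-separator is a $\theta'$-separator for all
$\theta'\le\theta$. Its queued jobs have their initial keys, so it suffices
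to intersect each block with $\{j:\bar\kappa_j<\theta'\}$.
\end{itemize}
The following lemma finds a separator before many jobs have run at or above
the level. Figure~\ref{fig:blocks} illustrates the proof.

\begin{figure}[tb]
\centering
\begin{tikzpicture}[x=1.05cm,y=.62cm,font=\scriptsize]
\foreach \a/\b/\h/\i in {1/4/3.3/1,4/6.5/2.2/2,6.5/9/1.1/3}{
 \draw[black!45,fill=black!10] (\a,\h) rectangle (\b,5);
 \draw[line width=1.8pt] (\a,\h)--(\b,\h);
 \node at ({(\a+\b)/2},4.2) {$B_{\i}$};
 \node[below] at ({(\a+\b)/2},\h) {$a_{\i}$ waits};
 \draw[dotted] (0,\h)--(\a,\h);
 \node[left] at (0,\h) {$\theta_{\i}$};
 \draw[dotted] (\b,0)--(\b,\h);
}
\draw[dotted] (0,5)--(1,5) (1,0)--(1,3.3);
\node[left] at (0,5) {$\theta$};
\draw[->] (0,0)--(9.8,0) node[right] {time};
\draw[->] (0,0)--(0,5.7) node[above] {key};
\node[below] at (1,0) {$u=t_0$};\node[below] at (4,0) {$t_1$};
\node[below] at (6.5,0) {$t_2$};\node[below] at (9,0) {$t_3=v$};
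\end{tikzpicture}
\caption{The chain in Lemma~\ref{lem:separator}. Place each job at the point
$(r_j,\bar\kappa_j)$. Apart from the jobs that run in slot $v$, the queue
$Q_\theta(v)$ consists of the jobs in the shaded blocks. The jobs
$a_1,a_2,a_3$ all run in slot $v$, which limits the number of
blocks.}\label{fig:blocks}
\end{figure}

\begin{lemma}[Finding a separator]\label{lem:separator}
For every level $\theta$ and every slot $u\le T$ there is a
$\theta$-separator $v\ge u$ with the following property. Every job that runs
in a slot of $[u,v)$ with a key of at least $\theta$ belongs to $X_v$.
\end{lemma}
If $Q_\theta(u)$ is empty, take $v=u$. For a nonempty queue, the proof has
three steps.

\paragraph*{A chain of waiting jobs.}
Put $t_0=u$ and $\theta_0=\theta$. As long as $Q_{\theta_{i-1}}(t_{i-1})$ is
nonempty, let $a_i$ be its job of largest key, let $\theta_i$ be this key,
and let $t_i>t_{i-1}$ be the next slot in which $a_i$ runs. Thus $a_i$ waits
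throughout $[t_{i-1},t_i)$ and has key $\theta_i$ throughout $[t_{i-1},t_i]$.
Since $\theta_0>\theta_1>\cdots$, the process stops at some $k\ge1$ with
\begin{equation}\label{eq:empty}
 Q_{\theta_k}(t_k)=\emptyset.
\end{equation}
Set $v=t_k$.

For $1\le i<k$, job $a_i$ runs in slot $t_i$ while $a_{i+1}$ waits with a
smaller key. By Lemma~\ref{lem:overtaking}, $a_i$ runs in every slot after
$t_i$ in which $a_{i+1}$ runs. Applying this for $i=h-1,\ldots,1$ shows that
$a_1,\ldots,a_h$ all run in slot $t_h$, for every $h\le k$. Since $a_{h+1}$
waits in that slot, the jobs $a_i$ are distinct. They all lie in $X_v$, so
$k\le m$.

\paragraph*{The other jobs.}
Let $j\notin X_v$. Then $j$ is none of the $a_i$, so its key never equals any
of $\theta_1,\ldots,\theta_k$. We claim the following.
\begin{itemize}
\item[(a)] If $1\le i\le k$ and $j$ is alive in a slot $t\in[t_{i-1},t_i]$
with $\kappa_j(t)>\theta_i$, then $j$ waits in every slot of $[t,v]$.
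\item[(b)] If $0\le i\le k$ and $j$ is alive in a slot $t\le t_i$ with
$\kappa_j(t)<\theta_i$, then $j$ is not alive in slot~$v$.
\end{itemize}
For~(a), suppose that $j$ runs in $[t,v]$, first in slot $t'$. Then $t'<v$,
so $t'\in[t_{h-1},t_h)$ for some $h\ge i$. Job $a_h$ waits in slot $t'$, and
$\kappa_j(t')=\kappa_j(t)>\theta_i\ge\theta_h$. Since $a_h\in X_v$,
Lemma~\ref{lem:overtaking} gives $j\in X_v$, a contradiction.

For~(b), suppose that $j$ is alive in slot $v$. We show by induction that
$\kappa_j(t_h)<\theta_h$ for $h=i,\ldots,k$. This holds for $h=i$, because
keys do not increase. Assume it for some $h<k$. If $j$ waits in slot $t_h$,
then $j\in Q_{\theta_h}(t_h)$, and $\kappa_j(t_h)<\theta_{h+1}$ by the choice
of $a_{h+1}$. If $j$ runs in slot $t_h$, then~(a) with index $h+1$ gives the
same inequality. In both cases $\kappa_j(t_{h+1})<\theta_{h+1}$. For $h=k$ we
obtain $j\in Q_{\theta_k}(t_k)$, contrary to~\eqref{eq:empty}.

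\paragraph*{The blocks.}
Let $U$ be the union of the blocks
\[
 B_i=\{j:t_{i-1}<r_j\le t_i,\ \theta_i<\bar\kappa_j<\theta\},
 \qquad i=1,\ldots,k.
\]
By~(a), a job of $U\setminus X_v$ waits from its release through slot $v$. So
it is fresh at $v$ and lies in $Q_\theta(v)$.

Conversely, let $j\in Q_\theta(v)$; then $j\notin X_v$. If $r_j\le u$,
then~(b) with $i=0$ gives $\kappa_j(u)\ge\theta>\theta_1$. By~(a), $j$ still
has this key in slot $v$, which contradicts $j\in Q_\theta(v)$. Hence
$t_{i-1}<r_j\le t_i$ for some $i$. Now~(b) gives $\bar\kappa_j>\theta_i$,
and~(a) gives $\bar\kappa_j=\kappa_j(v)<\theta$. So $j\in B_i$. This
proves~\eqref{eq:separator}, and $v$ is a $\theta$-separator.

Finally, a key of at least $\theta$ exceeds $\theta_1,\ldots,\theta_k$.
By~(a), no job outside $X_v$ runs in $[u,v)$ with such a key. This completes
the proof of Lemma~\ref{lem:separator}.

\section{A dynamic program over regions}\label{sec:dp}
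A \emph{region} $[s,t)$, with integers $0\le s<t\le T$, consists of the slots
$s,\ldots,t-1$. We first split the canonical schedule recursively into
regions. We then show that the work done in each of them has a short
description, and we search over all such descriptions.

\subsection{Splitting at separators}
A region $[s,t)$ is \emph{$\theta$-good} if $s$ and $t$ are
$\theta$-separators and at most $2m+1$ jobs run in some slot of the region
with a key of at least $\theta$. It is \emph{good} if it is $\theta$-good for
some level $\theta$.

\begin{lemma}[Splitting]\label{lem:splitting}
The region $[0,T)$ is good. Every good region with at least two slots is the
disjoint union of two good regions.
\end{lemma}
\begin{proof}
By~(S1), $[0,T)$ is good at level $nT+1$, which no key reaches. Let $[s,t)$
be good with $t-s\ge2$, and take the least $\theta$ for which it is
$\theta$-good. If there is a $\theta$-separator $z$ with $s<z<t$, then
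$[s,z)$ and $[z,t)$ are $\theta$-good.

Suppose that there is none. Then $\theta\ge2$ by~(S2). Apply
Lemma~\ref{lem:separator} with $u=s+1$. The resulting separator $v$ satisfies
$v\ge t$. So every job that runs in $[s,t)$ with a key of at least $\theta$
lies in $X_s\cup X_v$, a set of at most $2m$ jobs. Only one job can ever have
the key $\theta-1$. Together with~(S3), this shows that $[s,t)$ is
$(\theta-1)$-good, contrary to the choice of $\theta$.
\end{proof}

\subsection{The work of a region}
Job $j$ consists of the \emph{units} $(j,p_j),\ldots,(j,1)$, in this order.
When it runs in slot $t$, it processes the unit $(j,q_j(t))$. The \emph{work}
of a region is the set of units that the canonical schedule processes in it.

A set $Y$ of units is \emph{simple} if there are a block $B$, two unions
$U,U'$ of at most $m$ blocks each, and a set $Z$ of at most $4m+1$ jobs such
that $Y$ consists of
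\begin{itemize}
\item[(i)] all units of the jobs in $(U\cup B)\setminus(U'\cup Z)$, and
\item[(ii)] a possibly empty range of consecutive units of each job in $Z$.
\end{itemize}
This definition refers to the input only.

\begin{lemma}[Simple work]\label{lem:simple}
The work of every good region is simple.
\end{lemma}
\begin{proof}
Let $[s,t)$ be $\theta$-good. Let $Z$ consist of $X_s$, $X_t$, and the jobs
that run in $[s,t)$ with a key of at least $\theta$. Then $|Z|\le4m+1$, and
the units that any one job processes in the region are consecutive.
Using~\eqref{eq:separator}, write $Q_\theta(s)=U\setminus X_s$ and
$Q_\theta(t)=U'\setminus X_t$, and put
\[
 B=\{j:s<r_j\le t,\ \bar\kappa_j<\theta\}.
\]
Let $j\notin Z$, and suppose that $j$ runs in the region. Its key in the
first such slot is $\kappa_j(s)$, so $\kappa_j(s)<\theta$. If $r_j\le s$,
then $j\in Q_\theta(s)\subseteq U$. Otherwise $j\in B$. In both cases $j$ is
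fresh at $s$. It is not fresh at $t$, so $j\notin Q_\theta(t)$. Since
$j\notin X_t$, it follows that $j\notin U'$ and that $j$ is not alive in slot
$t$. Thus $j\in(U\cup B)\setminus U'$, and all its units are processed in the
region.

Now let $j\notin Z$ be a job of $U\cup B$ that does not run in the region. It
is unfinished at $s$, has $\kappa_j(s)<\theta$, and is released by $t$. So it
waits in slot $t$ with the same key, and $j\in Q_\theta(t)\subseteq U'$.
Hence the jobs outside $Z$ contribute exactly the units in~(i).
\end{proof}

\subsection{States and transitions}
A \emph{placement} of a set $Y$ of units in $[s,t)$ assigns a slot of the
region to every unit, subject to three rules. Slot $z$ receives at most $c_z$
units, no unit of job $j$ is placed before $r_j$, and the units of one job
receive strictly increasing slots in their order. A final unit $(j,1)$ in
slot $z$ costs $z+1-r_j$, and all other units cost nothing. The placements of
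all units in $[0,T)$ are exactly the slotted schedules, and their cost is the
total flow time.

A \emph{state} $(s,t,Y)$ consists of a region and a simple set. For a
one-slot region, let $F(s,s+1,Y)$ be the cost of putting all of $Y$ in slot
$s$, or $\infty$ if this is not a placement. For a longer region, let
\begin{equation}\label{eq:recurrence}
 F(s,t,Y)=\min\bigl\{F(s,z,Y_1)+F(z,t,Y_2)\bigr\}.
\end{equation}
The minimum ranges over all $s<z<t$ and all partitions of $Y$ into two
possibly empty simple sets $Y_1,Y_2$ such that, for every job, its units in
$Y_1$ precede its units in $Y_2$. Let $Y_{\mathrm{all}}$ be the set of all
units. It is simple, because the set of all jobs is a block.

\begin{lemma}[Correctness]\label{lem:table}
Every finite entry $F(s,t,Y)$ is the cost of a placement of $Y$ in $[s,t)$,
which can be read off from the minimizers. The entry
$F(0,T,Y_{\mathrm{all}})$ is the least total flow time of a slotted schedule.
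\end{lemma}
\begin{proof}
Placements for the two states on the right of~\eqref{eq:recurrence} combine
into a placement of $Y$, and their costs add. Induction on $t-s$ gives the
first assertion.

Next, let $[s,t)$ be a good region with work $Y$. By Lemma~\ref{lem:simple},
$(s,t,Y)$ is a state. We claim that its entry is at most the cost that the
canonical schedule incurs in the region. For one slot this holds by
definition. A longer region splits into two good regions by
Lemma~\ref{lem:splitting}. Their works are simple and form one of the
partitions in~\eqref{eq:recurrence}, so the claim follows by induction. For
the good region $[0,T)$, the claim bounds $F(0,T,Y_{\mathrm{all}})$ by the
optimum. The first assertion gives the reverse inequality.
\end{proof}

\section{Running time and identical machines}\label{sec:time}
\subsection{The size of the table}
A simple set is given by $2m+1$ blocks, some of which may be empty, and by at
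most $4m+1$ jobs with one range each. The number of simple sets is therefore
at most
\[
 \Sigma=(n^4+1)^{2m+1}\bigl(1+n(T+1)^2\bigr)^{4m+1}=(nT)^{O(m)}.
\]
Algorithm~\ref{alg:slotted} examines at most $(T+1)^3\Sigma^3$ tuples
$(s,z,t,Y,Y_1,Y_2)$. Each takes time polynomial in $nT$, since there are at
most $nT$ units. With Lemma~\ref{lem:table}, this proves the following.

\begin{lemma}[Slotted instances]\label{lem:slotted}
An optimal slotted schedule can be computed in $(nT)^{O(m)}$ time.
\end{lemma}

\begin{algorithm}[tb]
\caption{An optimal schedule for a slotted instance}\label{alg:slotted}
\begin{algorithmic}[1]
\Require Jobs $(r_j,p_j)$, horizon $T$, capacities $c_t\le m$
\State List all blocks, and from them all simple sets.
\For{each region $[s,t)$ in order of increasing length}
  \For{each simple set $Y$}
    \If{$t=s+1$}
      \State Test whether $Y$ can be placed in slot $s$, and set $F(s,t,Y)$.
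    \Else
      \State Evaluate~\eqref{eq:recurrence} and keep a minimizer.
    \EndIf
  \EndFor
\EndFor
\State Follow the minimizers from $(0,T,Y_{\mathrm{all}})$ and output the schedule.
\end{algorithmic}
\end{algorithm}

\subsection{The exact algorithm}
\begin{theorem}\label{thm:exact}
On $m$ identical machines with integer release times and sizes, a preemptive
schedule of minimum total flow time can be computed in $P^{O(m)}\poly(N)$
time, where $P=\sum_jp_j$.
\end{theorem}
\begin{proof}
After the reduction of Section~\ref{sec:model}, take the slotted instance
with $T=nP$ and $c_t=m$ for all $t$. Each of its slotted schedules is a
schedule on $m$ identical machines. Conversely, consider any schedule that
ends by time $T$. Let $x_{jt}$ be the work it does on job $j$ in $[t,t+1)$,
and let $d_j=\ceil{C_j}-1$. Then $x_{jd_j}\le C_j-d_j$, so
Lemma~\ref{lem:integral} gives a slotted schedule that is no worse. An
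optimal slotted schedule is thus optimal. Since $n\le P$,
Lemma~\ref{lem:slotted} finds one in $P^{O(m)}$ time.
\end{proof}

The total completion time differs from the total flow time by a constant. So
for every fixed $m$, the problem $Pm\,|\,r_j,\mathrm{pmtn}\,|\sum C_j$ is not
strongly NP-hard unless P$=$NP.

\section{Arbitrary data and different speeds}\label{sec:speeds}
We reduce the general problem to a slotted instance whose horizon is
polynomial in $n/\varepsilon$. We use the following theorem of Horvath, Lam,
and Sethi~\cite{HLS} and Gonzalez and Sahni~\cite{GS}. Jobs of sizes
$y_1\ge\cdots\ge y_n\ge0$ with a common release time have a preemptive
schedule of length at most $\Delta$ if and only if
\begin{equation}\label{eq:level}
 y_1+\cdots+y_\ell\le\Delta\,(\sigma_1+\cdots+\sigma_{\min\{\ell,m\}})
 \qquad(\ell=1,\ldots,n),
\end{equation}
and in that case such a schedule can be found in polynomial time.

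\subsection{The rounded instance}
Set
\[
 L=\ceil{5n^3/\varepsilon},\qquad \Delta=P/L,\qquad \omega=\Delta/L,\qquad
 T=(n+1)L^2.
\]
Cut the time line into \emph{periods} of length $\Delta$, and each period
into $L$ slots of length $\omega$. One unit stands for $\omega$ work. The
\emph{rounded instance} is the slotted instance with horizon $T$, release
slots $\widehat r_j=L\ceil{r_j/\Delta}$, and sizes
$\widehat p_j=\ceil{p_j/\omega}$. With $\widehat\sigma_i=\floor{L\sigma_i}$,
the $k$th slot of every period has capacity
\[
 c^{(k)}=|\{i:\widehat\sigma_i\ge k\}|\le m,\qquad k=1,\ldots,L.
\]
We write $\widehat C_j$ for completion times in the rounded instance,
measured in slots.

\begin{lemma}[Rounding]\label{lem:rounding}
The two instances are related as follows.
\begin{itemize}
\item[(a)] For every schedule that ends by time $nP$, the rounded instance
has a slotted schedule with
$\omega\sum_j\widehat C_j\le\sum_jC_j+n(n^2+n+2)\Delta$.
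\item[(b)] From a slotted schedule of the rounded instance, one can compute
in time polynomial in $N$ and $T$ a schedule with
$C_j\le\omega\widehat C_j+\Delta$ for all $j$.
\end{itemize}
\end{lemma}
\begin{proof}
For~(a), delay the schedule by $\Delta$, so that job $j$ does not run before
time $\omega\widehat r_j$. Lower the speed of machine $i$ to
$\widehat\sigma_i/L$, and raise the size of job $j$ to $\omega\widehat p_j$.
Machine~1 keeps speed~$1$. A job runs for at most $nP$ time, so it now lacks
at most $nP/L+\omega\le(n+1)\Delta$ work. At the former completion of each
job, suspend the schedule and finish that job on machine~1. Job $j$ then
completes by $C_j+(n^2+n+1)\Delta$. It does so in a period that ends at a
time
\[
 e_j\le C_j+(n^2+n+2)\Delta\le(n+1)P=\omega T.
\]
In each period, let $f_{ji}$ be the fraction of the period that job $j$
spends on machine $i$, and assign the amount
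$\sum_{i:\,\widehat\sigma_i\ge k}f_{ji}$ of job $j$ to the $k$th slot. Each
amount is at most~$1$, and the $k$th slot receives at most $c^{(k)}$ in
total. Job $j$ receives $\sum_if_{ji}\widehat\sigma_i$ in the period, which
is the work done on it there, measured in units. Lemma~\ref{lem:integral}
with $d_j=e_j/\omega-1$ now gives $\omega\sum_j\widehat C_j\le\sum_je_j$.

For~(b), fix a period. Any $\ell$ jobs together process at most
\[
 \sum_{k=1}^L\min\{\ell,c^{(k)}\}
 =\sum_{i\le\min\{\ell,m\}}\widehat\sigma_i
 \le L\sum_{i\le\min\{\ell,m\}}\sigma_i
\]
units in it. So the corresponding amounts of work satisfy~\eqref{eq:level}
and can be scheduled within the period on the original machines. All jobs
involved are released by the start of the period, since $\widehat r_j$ is a
multiple of $L$. Do this in every period and drop the work beyond $p_j$. Each
job completes by the end of the period that contains its last slot.
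\end{proof}

\subsection{The approximation scheme}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply the reduction of Section~\ref{sec:model}. The rounded instance has a
slotted schedule by Lemma~\ref{lem:rounding}(a). Compute an optimal one by
Lemma~\ref{lem:slotted}, and convert it by Lemma~\ref{lem:rounding}(b). By
both parts of that lemma and~\eqref{eq:LB}, the total flow time is at most
\[
 \OPT+n(n^2+n+3)\Delta\le\OPT+5n^3P/L\le\OPT+\varepsilon P
 \le(1+\varepsilon)\OPT.
\]
Since $T=O(n^7/\varepsilon^2)$, the dynamic program takes
$(n/\varepsilon)^{O(m)}$ time. The other steps are polynomial in $N$ and $T$.
\end{proof}

\paragraph*{Further directions.}
Lemma~\ref{lem:overtaking} moves jobs between machines and trades their
completion times. It therefore says nothing about schedules without migration
or about weighted flow time. We leave open whether the quasi-polynomial
schemes for these variants~\cite{Bansal,ARW24} can be made polynomial for
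fixed $m\ge2$. Our results also do not improve the approximation ratio when
$m$ is part of the input.

\section*{AI Usage Disclosure}
This manuscript, including its proofs, was produced by an AI system.

\begin{thebibliography}{99}\small
\bibitem{ARW23} A.~Armbruster, L.~Rohwedder, and A.~Wiese. A PTAS for
minimizing weighted flow time on a single machine. In \emph{STOC}, 2023.
\bibitem{ARW24} A.~Armbruster, L.~Rohwedder, and A.~Wiese. Simpler constant
factor approximation algorithms for weighted flow time -- now for any
$p$-norm. In \emph{SODA}, 2024.
\bibitem{Bansal} N.~Bansal. Minimizing flow time on a constant number of
machines with preemption. \emph{Oper. Res. Lett.} 33, 2005.
\bibitem{Baptiste} P.~Baptiste. Scheduling equal-length jobs on identical
parallel machines. \emph{Discrete Appl. Math.} 103, 2000.
\bibitem{BBCDKS} P.~Baptiste, P.~Brucker, M.~Chrobak, C.~D\"urr,
S.~A. Kravchenko, and F.~Sourd. The complexity of mean flow time scheduling
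problems with release times. \emph{J. Sched.} 10, 2007.
\bibitem{BCKQSS} P.~Baptiste, J.~Carlier, A.~Kononov, M.~Queyranne,
S.~Sevastyanov, and M.~Sviridenko. Integer preemptive scheduling on parallel
machines. \emph{Oper. Res. Lett.} 40, 2012.
\bibitem{BCDP} O.~Bellenguez-Morineau, M.~Chrobak, C.~D\"urr, and D.~Prot. A
note on NP-hardness of preemptive mean flow-time scheduling for parallel
machines. \emph{J. Sched.} 18, 2015.
\bibitem{CK} C.~Chekuri and S.~Khanna. Approximation schemes for preemptive
weighted flow time. In \emph{STOC}, 2002.
\bibitem{DLY} J.~Du, J.~Y.-T. Leung, and G.~H. Young. Minimizing mean flow
time with release time constraint. \emph{Theoret. Comput. Sci.} 75, 1990.
\bibitem{FG} A.~Federgruen and H.~Groenevelt. Preemptive scheduling of
uniform machines by ordinary network flow techniques. \emph{Management Sci.}
32, 1986.
\bibitem{GK} N.~Garg and A.~Kumar. Better algorithms for minimizing average
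flow-time on related machines. In \emph{ICALP}, 2006.
\bibitem{GS} T.~Gonzalez and S.~Sahni. Preemptive scheduling of uniform
processor systems. \emph{J. ACM} 25, 1978.
\bibitem{HLS} E.~C. Horvath, S.~Lam, and R.~Sethi. A level algorithm for
preemptive scheduling. \emph{J. ACM} 24, 1977.
\bibitem{Hwang} J.~Hwang. An EPTAS for vector scheduling with time intervals.
arXiv preprint, September 2026.
\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have
strongly exponential complexity? \emph{J. Comput. Syst. Sci.} 63, 2001.
\bibitem{Lawler} E.~L. Lawler. A ``pseudopolynomial'' algorithm for
sequencing jobs to minimize total tardiness. \emph{Ann. Discrete Math.} 1,
1977.
\bibitem{LR} S.~Leonardi and D.~Raz. Approximating total flow time on
parallel machines. In \emph{STOC}, 1997; \emph{J. Comput. Syst. Sci.} 73,
2007.
\bibitem{OpenAI} OpenAI. A polynomial-time algorithm for three-machine
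unit-job scheduling. Preprint, github.com/openai/math, September 2026.
\bibitem{Schaefer} T.~J. Schaefer. The complexity of satisfiability problems.
In \emph{STOC}, 1978.
\bibitem{Schrage} L.~Schrage. A proof of the optimality of the shortest
remaining processing time discipline. \emph{Oper. Res.} 16, 1968.
\bibitem{SW} P.~Schuurman and G.~J. Woeginger. Polynomial time approximation
algorithms for machine scheduling: ten open problems. \emph{J. Sched.} 2,
1999.
\end{thebibliography}

\appendix
\section{A lower bound on the exponent}\label{app:lower}
\begin{proposition}\label{prop:lower}
Assume the Exponential Time Hypothesis (ETH), and let $f$ be any function.
Total flow time on $m$ identical machines with integer data cannot be
minimized in $f(m)P^{o(m)}\poly(N)$ time. Nor can it be approximated within
$1+\varepsilon$ in $f(m)(n/\varepsilon)^{o(m)}\poly(N)$ time.
\end{proposition}
We encode a formula as a sum of $d=m-1$ dimensional vectors, then as a
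slotted instance, and finally as an instance on identical machines.

\subsection{From formulas to vectors}
An instance of one-in-three satisfiability has $h$ clauses, each a nonempty
set of at most three variables. It asks for a set $S$ of variables that meets
every clause exactly once. By the sparsification lemma~\cite{IPZ} and the
linear-size reduction from 3-SAT~\cite{Schaefer}, ETH gives a constant
$\gamma>0$ such that this cannot be decided in $O(2^{\gamma h})$ time. We may
assume that every variable occurs in a clause.

Split the clauses into $d$ groups of at most $\ceil{h/d}$, and give every
clause its own base-$4$ digit within its group. For a variable $i$, let
$v_{i\ell}$ have digit $1$ at the clauses of group $\ell$ that contain $i$,
and digit $0$ elsewhere. Let $b_\ell$ have digit $1$ at all clauses of group
$\ell$. No carries occur, so $S$ is a solution if and only if
$\sum_{i\in S}v_{i\ell}=b_\ell$ for all $\ell$. Put
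\[
 g_{i\ell}=\sum_{k\le\ell}v_{ik},\quad G_\ell=\sum_{k\le\ell}b_k,\quad
 \pi_i=\sum_{\ell=1}^dg_{i\ell},\quad G=\sum_{\ell=1}^dG_\ell,\quad
 \Pi=\sum_i\pi_i.
\]
Then $S$ is a solution if and only if
\begin{equation}\label{eq:knapsack}
 \sum_{i\in S}g_{i\ell}\le G_\ell\quad(\ell=1,\ldots,d)
 \qquad\text{and}\qquad\sum_{i\in S}\pi_i\ge G,
\end{equation}
because the last inequality forces equality in all the others.

\subsection{The slotted instance}
Let $n_0$ be the number of variables plus $d$, and set
\[
 H=1+\max_\ell b_\ell+2\sum_ig_{id},\qquad W=H+2\sum_ig_{id},\qquad
 M=n_0(W+1)+2.
\]
For each variable $i$ in turn, the time line has three stretches:
\begin{itemize}
\item[(i)] a \emph{window} with $v_{i\ell}$ slots of capacity $\ell$ for each
$\ell=1,\ldots,d$, so $g_{id}$ slots in all;
\item[(ii)] a \emph{pause} of $M\pi_i$ slots of capacity $0$;
\item[(iii)] $g_{id}$ slots of capacity $d+1$.
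\end{itemize}
Then come $H$ slots of capacity $d$ and a \emph{final pause} of $M(\Pi+1)$
slots of capacity $0$, which ends at time $T_0$. All later slots have
capacity $m$. Before the final pause, exactly $W$ slots have positive
capacity. Let $A_\ell$ of them have capacity at least $\ell$.

There are $n_0$ \emph{main jobs}. Variable $i$ has a job of size $g_{id}$,
released at the start of its window. For $\ell=1,\ldots,d$, the $\ell$th
\emph{long job} has size $A_\ell-b_\ell$ and is released at time~$0$. Put
$\Phi=M(d\Pi+\Pi-G)+n_0W$.

\begin{lemma}[Main jobs]\label{lem:main-jobs}
If the formula has a solution, some slotted schedule has total flow time at
most $\Phi$. If some slotted schedule has total flow time at most
$\Phi+n_0+1$, the formula has a solution.
\end{lemma}
\begin{proof}
Given a solution $S$, run the job of each $i\in S$ in its window and the job
of each $i\notin S$ in its stretch~(iii). For $\ell\le d$, exactly
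$A_\ell-\sum_{i\in S}v_{i\ell}=A_\ell-b_\ell$ slots before the final pause
have at least $\ell$ free places. Run the $\ell$th long job in these slots.
The pauses contribute $dM\Pi$ to the flow time of the long jobs and
$M(\Pi-G)$ to that of the other jobs. The remaining slots contribute at most
$n_0W$.

Conversely, consider a slotted schedule of total flow time at most
$\Phi+n_0+1<M(d\Pi+\Pi-G+1)$. A long job has size at least
$H-b_\ell>2\sum_ig_{id}$, so it waits through the pauses of all variables.
This accounts for flow time $dM\Pi$. Hence no job waits through the final
pause. Let $S$ be the set of variables whose jobs complete before their
pauses. The job of each $i\notin S$ has flow time at least $M\pi_i$, so
$\sum_{i\notin S}\pi_i\le\Pi-G$. This is the last inequality
of~\eqref{eq:knapsack}.

The job of each $i\in S$ runs in all slots of its window, and $g_{i\ell}$ of
these have capacity at most $\ell$. So the first $\ell$ long jobs process at
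most $A_1+\cdots+A_\ell-\sum_{i\in S}g_{i\ell}$ units before the final pause.
Their total size is $A_1+\cdots+A_\ell-G_\ell$, which gives the other
inequalities of~\eqref{eq:knapsack}.
\end{proof}

\subsection{Removing the capacities}
\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $V=\sum_{t<T_0}(m-c_t)$ and $R=16mT_0^2(\Phi+V+2)$. On $m$ identical
machines, take the main jobs and add \emph{filler jobs} of size $1/R$. For
every slot $t<T_0$, release $m-c_t$ of them at each of the times
$t,t+1/R,\ldots,t+(R-1)/R$. Their total size is $V$.

\emph{A solution gives a cheap schedule.} Run every filler job at its release
and the main jobs as in Lemma~\ref{lem:main-jobs}. The total flow time is at
most $\Phi+V$.

\emph{A cheap schedule gives a solution.} Consider a schedule of total flow
time at most $\Phi+V+1$. The filler jobs contribute at least $V$, so the main
jobs contribute at most $\Phi+1$. Put $\delta=1/(2T_0)$, and suppose that the
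main jobs receive more than $c_t+\delta$ work in some slot $t<T_0$. Then more
than $\delta$ of the filler work released in that slot remains at time $t+1$,
and more than $\delta/2$ remains at time $t+1+\delta/(2m)$. So more than
$\delta R/2$ filler jobs have flow time at least $\delta/(2m)$ each. Their
total exceeds $\delta^2R/(4m)=\Phi+V+2$, a contradiction.

Now take the flow network in which main job $j$ supplies its size and can
send one unit to each of the slots $r_j,\ldots,\ceil{C_j}-1$, and slot $t$
absorbs at most $c_t$. After removing at most $\delta$ work from each slot
$t<T_0$, the schedule is a flow that misses the total supply by at most
$1/2$. The maximum flow is integral, so it routes the whole supply. This
gives a slotted schedule of the main jobs with total flow time at most
$\Phi+1+n_0$. By Lemma~\ref{lem:main-jobs}, the formula has a solution.

\emph{The running time.} Multiply all times and sizes by $R$ to make them
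integers. An exact algorithm decides the formula, and so does a
$(1+\varepsilon)$-approximation with $\varepsilon=1/(\Phi+V)$. The quantities
$n$, $P$, $N$, $1/\varepsilon$, and the construction time are bounded by
polynomials of absolute degree in $d$, $h$, and $4^{\ceil{h/d}}$. For fixed
$d$ they are therefore $O(2^{\beta h/d})$, where $\beta$ does not depend on
$d$. Either algorithm in the proposition would thus decide the formula in
$O(2^{\eta_dh})$ time, with $\eta_d\to0$ as $d\to\infty$. For a sufficiently
large constant $d$ we have $\eta_d\le\gamma$, which contradicts ETH.
\end{proof}

\end{document}
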